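\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\CEG}{CEG}
\DeclareMathOperator{\Cpx}{Cpx}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\pvd}{pvd}
\newcommand{\ceg}{\mathcal{CEG}}
\newcommand{\uCEG}{\underline{\CEG}}
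\newcommand{\dv}{\operatorname{\underline{dim}}}
\newcommand{\F}{\mathcal F}
\newcommand{\h}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathbf Y}
\newcommand{\oD}{\overrightarrow{\Delta}}

\title{Cluster braid groups of arbitrary Coxeter diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F36, 13F60, 16G20, 20F55}
\keywords{braid groups, cluster exchange groupoids, Coxeter diagrams, cluster complexes, dual Artin groups}

\begin{document}

\begin{abstract}
Han, He and Qiu proved that the fundamental group of the cluster exchange groupoid of a finite Coxeter-Dynkin diagram is its Artin braid group. We prove this for every Coxeter diagram with any acyclic orientation, and give a closed formula for the image of each local twist. Along the way we show that the cluster complex is contractible in every infinite type, and that every dual Artin group is canonically isomorphic to the standard one.
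\end{abstract}

\maketitle

%=========================================================
\section{Introduction}
%=========================================================
A Coxeter diagram $\Delta$ determines a Coxeter group $W$ and an Artin braid group $\Br\Delta$. Once $\Delta$ is oriented, cluster theory provides a further group. King and Qiu \cite{KQ} double each edge of the cluster exchange graph and impose square, pentagon and hexagon relations. The result is the \emph{cluster exchange groupoid}. Its 2-cycles are the \emph{local twists}, and those at a cluster tilting object (CTO) $\Y$ generate the \emph{cluster braid group} $\CT(\Y)$.

For Dynkin quivers, $\CT(\Y)$ is the Artin group and is the whole fundamental group of the groupoid \cite[Thm.~2.16]{KQ}. The same paper treats unpunctured marked surfaces. Han, He and Qiu \cite[Thm.~1.1]{HHQ} extend the Dynkin case to all finite Coxeter diagrams, by means of weighted foldings and Crisp's embeddings of Artin groups of finite type. We remove the finiteness hypothesis. The groupoid $\ceg(\Delta)$ of an arbitrary acyclic weighted quiver is constructed in Section~\ref{sec:cluster}, and it agrees with those of \cite{KQ,HHQ} where these are defined.

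\begin{thm}[Theorem~\ref{thm:main}]\label{thm:A}
Let $\oD$ be any Coxeter diagram on finitely many vertices, with weights in $\{2,3,\dots,\infty\}$ and an acyclic orientation. For every weighted CTO $\Y$ there is an isomorphism
\[
\pi_1(\ceg(\Delta),\Y)=\CT_\Delta(\Y)\xrightarrow{\ \sim\ }\Br\Delta,\qquad t_i\longmapsto b_{\gamma_i}.
\]
Here $\gamma_i$ is the positive root labelling the $i$-th mutation at $\Y$, and $b_\gamma$ is the explicit braid \eqref{eq:b}. At the initial CTO the local twists go to the standard generators.
\end{thm}

In particular, the theorem covers every acyclic quiver, tame or wild. The equality and the isomorphism come from the next two results, respectively.

\begin{thm}[Theorem~\ref{thm:cpx} and Corollary~\ref{cor:pi1}]\label{thm:B}
The cluster complex of $\oD$ is homotopy equivalent to a sphere if $W$ is finite, and is contractible otherwise. The fundamental group of the unoriented exchange graph is generated by its $(m+2)$-gons.
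\end{thm}

Qiu and Tang \cite{QT} proved this for Dynkin and Euclidean quivers. The fundamental group for acyclic seeds is also the subject of a conjecture of Kim and Yamazaki \cite{KY}.

\begin{thm}[Theorem~\ref{thm:dual}]\label{thm:C}
For every Coxeter system of finite rank and every Coxeter element $c$, the canonical map from the Artin group to the dual Artin group of $c$ is an isomorphism.
\end{thm}

This settles the dual Artin isomorphism problem. The answer was known in finite type \cite{Be,BW}, in affine type \cite{MS}, in rank three \cite{DPS}, when all weights are at least $4$ \cite{OB}, and for certain combinations of such groups; see \cite{OB} for the history.

The main step is to attach a braid $b_\gamma$ to each real Schur root $\gamma$. We use Dyer's signed lifts of $W$ to $\Br\Delta$, the Mikado braids of \cite{DG}. In finite type, their relation to dual braids and shards is studied in \cite{DG,Go,DW}. We take the signs from a stability condition, and show that the braid does not change inside the stability domain of an exceptional representation. This is a weighted form of the principle of Dana, Speyer and Thomas \cite{DST} that such domains are shards. All relations can then be checked in rank two. For Theorem~\ref{thm:B} we compare the cluster complex with the Tits cone.

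Theorems~\ref{thm:A}--\ref{thm:C} do not use the recently announced solution of the $K(\pi,1)$ conjecture. Only Corollary~\ref{cor:st} uses the related preprint \cite{OAI}. It identifies the cluster braid group with the spherical twist group for acyclic quivers with at most double arrows. Mutation classes without an acyclic member are not treated.

Section~\ref{sec:unfold} sets up unfoldings and exceptional sequences. Section~\ref{sec:roots} constructs the braids $b_\gamma$ and proves Theorem~\ref{thm:C}. Section~\ref{sec:cluster} defines the groupoid and proves Theorems~\ref{thm:B} and~\ref{thm:A}.

%=========================================================
\section{Weighted graphs and their unfoldings}\label{sec:unfold}
%=========================================================
\subsection{Braid groups and roots}
A \emph{weighted graph} $\Delta$ on $\{1,\dots,n\}$ is given by weights $m_{ij}=m_{ji}\in\{2,3,\dots,\infty\}$ for $i\ne j$, where $2$ means that there is no edge. Its braid group is
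\[
\Br\Delta=\big\langle b_1,\dots,b_n\ \big|\ \underbrace{b_ib_jb_i\cdots}_{m_{ij}}=\underbrace{b_jb_ib_j\cdots}_{m_{ij}}\ \text{ for } m_{ij}<\infty\big\rangle .
\]
Fix an acyclic orientation $\oD$, and number the vertices so that each arrow $i\to j$ has $i<j$. Put $a_{ij}=2\cos(\pi/m_{ij})$ if $m_{ij}<\infty$, and allow $a_{ij}\ge2$ if $m_{ij}=\infty$. On $V=\bigoplus_i\mathbb R\alpha_i$ define
\[
\langle\alpha_i,\alpha_i\rangle=1,\qquad \langle\alpha_i,\alpha_j\rangle=-a_{ij},\qquad \langle\alpha_j,\alpha_i\rangle=0\qquad(i<j),
\]
and set $(v,v')=\langle v,v'\rangle+\langle v',v\rangle$ and $\omega(v,v')=\langle v,v'\rangle-\langle v',v\rangle$.

Write $s_\gamma(v)=v-(\gamma,v)\gamma$. The reflections $s_i=s_{\alpha_i}$ generate the Coxeter group $W$, with root system $\Phi=\Phi^+\sqcup-\Phi^+$ \cite{Vi}. To a word $s_{i_1}\cdots s_{i_k}$ we attach the roots
\begin{equation}\label{eq:zeta}
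\zeta_j=s_{i_1}\cdots s_{i_{j-1}}(\alpha_{i_j}),\qquad 1\le j\le k.
\end{equation}
For a reduced word of $w$ they list the set $N(w)=\{\beta\in\Phi^+\mid w^{-1}\beta\in-\Phi^+\}$.

\subsection{Unfoldings}
We use the fusion categorical form of weighted folding \cite{He,EH,QZ}. Let $\F$ be a fusion category over $\mathbb C$, with set of simple objects $\Irr\F$. Write $|u|$ for the Frobenius-Perron dimension. It is additive, multiplicative and invariant under duals, and on nonzero objects its values lie in $\{2\cos(\pi/m)\mid m\ge3\}\cup[2,\infty)$ \cite[\S3.3]{EGNO}.

Choose $\F$ and objects $U_{ij}\in\F$ with $|U_{ij}|=a_{ij}$ for $i<j$. This is possible for every $\Delta$: take a Deligne product of Temperley-Lieb-Jones categories, and $U_{ij}=\mathbf 1\oplus\mathbf 1$ for the weight $\infty$. For an ordinary acyclic quiver, take $\F$ to be vector spaces and $U_{ij}$ the span of the arrows $i\to j$.

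Let $\h$ be the category of families of objects $M_i\in\F$ with maps $U_{ij}\otimes M_i\to M_j$. As $\F$ is semisimple, $\h\simeq\rep\Lambda$ for an acyclic quiver $\Lambda$ on $\{1,\dots,n\}\times\Irr\F$, the \emph{unfolding} of $\oD$. The category $\F$ acts on $\h$ by exact functors $M\mapsto Mu=M\otimes u$, and the action of $u^*$ is adjoint on both sides to that of $u$. Put
\[
\hom(M,N)=\sum_{u\in\Irr\F}|u|\dim\Hom(Mu,N),\qquad \ext(M,N)=\sum_{u\in\Irr\F}|u|\dim\Ext^1(Mu,N).
\]
Frobenius reciprocity gives $\hom(Mu,N)=\hom(M,Nu)=|u|\hom(M,N)$, and likewise for $\ext$. From now on $u,v$ denote simple objects of $\F$. For inductive arguments we isolate the properties of $\h$ that matter.

\begin{Def}
A \emph{weighted category} of rank $n$ is a category $\h\simeq\rep\Lambda$, with $\Lambda$ finite and acyclic, together with such an action of $\F$ and objects $S_1,\dots,S_n$. We require that the $S_iu$ list the simple objects without repetition, and that $\ext(S_j,S_i)=0$ for $j\ge i$.
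\end{Def}

The numbers $a_{ij}=\ext(S_i,S_j)$ are dimensions of objects of $\F$. So they define a weighted quiver, which in the construction above is $\oD$. Set
\[
\dv M=\sum_{i,u}|u|\,[M:S_iu]\,\alpha_i\in V,
\]
and let $|M|$ be the sum of the coordinates of $\dv M$. Then $\dv(Mu)=|u|\dv M$. Checking on simple objects gives
\[
\hom(M,N)-\ext(M,N)=\langle\dv M,\dv N\rangle .
\]
We often write $M$ for $\dv M$ inside linear and bilinear forms. If $P_i$ is the projective cover of $S_i$, then $P_iu$ is that of $S_iu$ by adjunction, and $\hom(P_i,M)$ is the $\alpha_i$-coordinate of $\dv M$.

\subsection{Weighted exceptional sequences}
We recall two facts about $\rep\Lambda$. A subcategory is \emph{wide} if it is closed under kernels, cokernels and extensions.
\begin{enumerate}
\item[(E1)] If $X,Y$ are indecomposable and $\Ext^1(Y,X)=0$, then any nonzero map $X\to Y$ is injective or surjective. There is no oriented cycle of nonzero non-isomorphisms between the indecomposable summands of a rigid module \cite[\S4]{HR}.
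\item[(E2)] An exceptional sequence of length $r$ generates a wide subcategory equivalent to the representations of an acyclic quiver with $r$ vertices. In a complete sequence, an initial segment generates the right perpendicular category of the other terms \cite{CB1}.
\end{enumerate}

An object $X$ is \emph{weighted exceptional} if $\hom(X,X)=1$ and $\ext(X,X)=0$. Equivalently, the $Xu$ are exceptional and mutually orthogonal. A sequence $(X_1,\dots,X_r)$ of such objects is a \emph{weighted exceptional sequence} if $\hom(X_j,X_i)=\ext(X_j,X_i)=0$ for $j>i$. It is \emph{complete} if $r=n$. The objects $X_iu$ then form an ordinary exceptional sequence.

Write $(-,-)_\Lambda$ for the symmetrized Euler form on $K_0(\h)$. For weighted exceptional $X$, let $\hat s_X=\prod_us_{[Xu]}$, an element of the Weyl group of $\Lambda$. We have
\begin{equation}\label{eq:fold}
\sum_u|u|\,([Xu],[N])_\Lambda=(X,N),\qquad\text{hence}\qquad \dv\circ\,\hat s_X=s_{\dv X}\circ\dv .
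\end{equation}

For a weighted exceptional pair $(X,Y)$, form the triangle
\[
\textstyle\bigoplus_u\Hom^\bullet(Xu,Y)\otimes Xu\longrightarrow Y\longrightarrow L .
\]
Here $L$ is the projection of $Y$ to the right perpendicular category of the $Xu$ in $D^b(\h)$. This projection commutes with the action and is fully faithful on the left perpendicular category. So $L$ is a shift of a weighted exceptional object $Y'$, with $\dv Y'=\pm s_{\dv X}(\dv Y)$.

Replacing consecutive terms $(X,Y)$ by $(Y',X)$, or the inverse operation, is a \emph{braid move}. It preserves weighted exceptional sequences and the wide subcategories that they generate. On the reflections $s_{\dv X_i}$ it induces the Hurwitz move. Any subsequence can be moved to either end by braid moves without changing its terms.

\begin{lem}\label{lem:dich}
Let $(X,Y)$ be a weighted exceptional pair with $\hom(X,Y)\neq0$. Then one of the following holds for all $Z$:
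\[
\ext(Y,Z)=0\ \Rightarrow\ \ext(X,Z)=0,\qquad\text{or}\qquad \ext(Z,X)=0\ \Rightarrow\ \ext(Z,Y)=0.
\]
In particular $\ext(X,Y)=0$.
\end{lem}
\begin{proof}
A nonzero map $Xu\to Y$ is injective or surjective by (E1), and $\Ext^1$ is right exact in each variable. For the last claim take $Z=Y$ or $Z=X$.
\end{proof}

The next proof adapts Ringel's argument \cite{Ri}. The corresponding statement for reflections in Coxeter groups is due to Wegener \cite{We}.

\begin{prop}\label{prop:ringel}
Braid moves transform any weighted exceptional sequence into one with $\hom(X_i,X_j)=0$ for all $i\ne j$. The $X_iu$ are then the simple objects of the wide subcategory generated by the sequence, which is therefore a weighted category.
\end{prop}
\begin{proof}
The second assertion holds because pairwise Hom-orthogonal bricks are the simple objects of the wide subcategory that they generate.

For the first, note that $|\cdot|$ takes values in a discrete set. Choose a sequence in the orbit minimizing $\sum|X_i|$. Suppose that $\hom(X_i,X_j)\neq0$ for some $i<j$, with $j-i$ minimal. By Lemma~\ref{lem:dich}, one of $X_i,X_j$ is orthogonal to all the terms between them. So we may assume that they are adjacent. Call them $X,Y$, and put $a=\langle X,Y\rangle>0$.

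Braid moves on this pair give pairs $(Z_k,Z_{k+1})$, $k\in\mathbb Z$, with $\dv Z_k=\pm z_k$, where
\[
z_0=\dv X,\quad z_1=\dv Y,\quad z_{k-1}+z_{k+1}=az_k,\quad \langle z_k,z_{k+1}\rangle=a .
\]
We claim that both signs occur. If $a<2$, the coordinate sums of the $z_k$ oscillate. If $a\geq 2$, the $z_k$ are distinct and $s_{z_0}z_k=-z_{-k}$. Were all signs positive, \eqref{eq:fold} would show that $\hat s_X$ makes the infinitely many positive roots $[Z_k]$ of $\Lambda$ negative. This is impossible.

So some consecutive pair $(A,B)$ has $\langle A,B\rangle=-a$. By Lemma~\ref{lem:dich} we have $\hom(A,B)=0$, so $X$ and $Y$ are filtered by the $Au$ and $Bu$. The matrix expressing $\dv X,\dv Y$ through $\dv A,\dv B$ is invertible and has entries in $\{0\}\cup[1,\infty)$. It is not a permutation matrix, as $(X,Y)\ne(A,B)$ for the symmetric form. Hence $|X|+|Y|>|A|+|B|$, contradicting minimality.
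\end{proof}

For a complete sequence, the resulting terms are the $S_i$, up to order and the action of invertible objects. So the dimension vectors of the terms of any complete sequence lie in $\Phi^+$. We call these vectors \emph{Schur roots}. Moreover, if a weighted subcategory is generated by part of a complete sequence, then its positive roots are positive roots of $\h$.

\begin{Ex}\label{ex:two}
Take a weighted category of rank two, with $A=S_1$, $B=S_2$ and simple roots $\alpha,\beta$. Let $a=\ext(A,B)$ and let $m$ be its weight. Up to invertible objects, the complete sequences are the pairs $(Z_k,Z_{k+1})$ obtained from $(Z_0,Z_1)=(A,B)$ by braid moves.

Define $q_0=0$, $q_1=1$ and $q_{k-1}+q_{k+1}=aq_k$. Then $q_{-k}=-q_k$, and $q_k>0$ for $0<k<m$. The roots $z_k=\dv Z_k$ are
\[
z_{-k}=q_{k+1}\alpha+q_k\beta,\qquad z_{k+1}=q_k\alpha+q_{k+1}\beta\qquad(0\le k<m).
\]
If $m<\infty$, the sequence $Z_k$ has period $m$ up to invertible objects, and we read indices modulo $m$. We have $\langle z_k,z_{k+1}\rangle=a$ for $k\neq0$, while $\langle z_0,z_1\rangle=-a$.
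\end{Ex}

%=========================================================
\section{Braids associated to Schur roots}\label{sec:roots}
%=========================================================
\subsection{Signed lifts}
Call $\theta\in V^*$ \emph{regular} if it vanishes on no root. Regular forms are dense. For regular $\theta$ and a word $s_{i_1}\cdots s_{i_k}$, not necessarily reduced, set
\[
g_\theta(s_{i_1}\cdots s_{i_k})=b_{i_1}^{\sgn\theta(\zeta_1)}\cdots b_{i_k}^{\sgn\theta(\zeta_k)},
\]
with $\zeta_j$ as in \eqref{eq:zeta}. The following lemma is due to Dyer, cf.\ \cite{DG}.

\begin{lem}\label{lem:dyer}
The braid $g_\theta(w)$ depends only on $w\in W$ and the signs of $\theta$ on $N(w)$. Moreover,
\begin{equation}\label{eq:cocycle}
g_\theta(ww')=g_\theta(w)\,g_{\theta\circ w}(w').
\end{equation}
\end{lem}
\begin{proof}
Formula \eqref{eq:cocycle} is clear for words, so it suffices to check the defining relations of $W$. The word $s_is_i$ has roots $\alpha_i,-\alpha_i$, and it lifts to $1$.

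The two alternating words of length $m=m_{ij}$ run through the positive roots in the plane of $\alpha_i,\alpha_j$, in opposite angular orders. So the sign of $\theta$ changes at most once along them. Exchanging $i$ and $j$ if necessary, the first word has $p$ positive signs followed by $m-p$ negative ones. Write $h_1,h_2,\dots$ for $b_i,b_j,b_i,\dots$. The required identity is
\[
h_1\cdots h_p\,h_{p+1}^{-1}\cdots h_m^{-1}=h_2^{-1}\cdots h_{m-p+1}^{-1}\,h_{m-p+2}\cdots h_{m+1}.
\]
After clearing inverses, this is the braid relation.
\end{proof}

\subsection{Stability domains}
For a weighted exceptional object $X$, let $D(X)$ be the set of $\theta\in V^*$ such that $\theta(X)=0$ and $\theta(N)<0$ for every proper nonzero subobject $N$ of every $Xu$. This set is convex. Part (1) below is Schofield's canonical stability \cite{Sc}.

\begin{lem}\label{lem:stab}
Let $X$ be weighted exceptional.
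\begin{enumerate}
\item The form $\omega(X,-)$ lies in $D(X)$.
\item Let $(X_1,\dots,X_n)$ be complete, and suppose that the $Xu$ are simple in the wide subcategory $\mathcal W$ generated by $(X_1,\dots,X_r)$. Then $\sum_{j>r}c_j\langle X_j,-\rangle\in D(X)$ for all $c_j>0$.
\end{enumerate}
\end{lem}
\begin{proof}
Both forms vanish on $X$. Let $0\ne N\subsetneq Xu$.

(1) We have $\ext(N,X)=0$, $\hom(N,X)>0$ and $\hom(X,N)=0$. So $\langle X,N\rangle\le0<\langle N,X\rangle$.

(2) For $j>r$ we have $\hom(X_j,N)=0$, so the value on $N$ is $-\sum c_j\ext(X_j,N)$. If this were zero, then $N\in\mathcal W$ by (E2), contradicting simplicity.
\end{proof}

\begin{prop}\label{prop:key}
Let $X$ be weighted exceptional with $\gamma=\dv X\in\Phi^+$, and let $\theta\in D(X)$. Then $\theta(\beta)\ne0$ for every $\beta\in N(s_\gamma)\setminus\{\gamma\}$.
\end{prop}
\begin{proof}
Let $\beta\in\Phi^+\setminus\{\gamma\}$ satisfy $\theta(\beta)=0$. We show that $s_\gamma\beta$ is positive. Write $\beta=s_{i_1}\cdots s_{i_k}\alpha_j$. By \eqref{eq:fold}, the real root $\hat s_{S_{i_1}}\cdots\hat s_{S_{i_k}}[S_j]$ of $\Lambda$ is mapped to $\beta$ by $\dv$, so it is positive. By Kac's theorem \cite{Ka}, it is the class of an indecomposable $L\in\h$.

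Put $\lambda_{(i,u)}=\theta(S_iu)$, and let $\Pi^\lambda$ be the deformed preprojective algebra. Its modules are the representations of the double $\overline\Lambda$ satisfying $\sum_{e\in\Lambda_1}[e,e^*]=\lambda$. Taking traces shows that $\theta$ vanishes on each finite-dimensional $\Pi^\lambda$-module. Conversely, a representation of $\Lambda$ extends to a $\Pi^\lambda$-module if $\theta$ vanishes on each of its direct summands \cite[Thm.~3.3]{CB2}.

Extend $L$ and all the $Xu$ in this way. Since $\theta\in D(X)$, the $Xu$ become simple $\Pi^\lambda$-modules, and they are pairwise non-isomorphic. The module $L$ is indecomposable, and it is none of the $Xu$ because $\beta$ is not proportional to $\gamma$.

For $\Pi^\lambda$-modules $M,N$ consider the complex
\[
\bigoplus_{p\in\Lambda_0}\Hom(M_p,N_p)\longrightarrow\bigoplus_{e\in\overline\Lambda_1}\Hom(M_{s(e)},N_{t(e)})\longrightarrow\bigoplus_{p\in\Lambda_0}\Hom(M_p,N_p),
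\]
as in \cite[Lem.~1]{CB3}. Its maps are $f\mapsto(N_ef-fM_e)_e$ and $(g_e)\mapsto\sum_e\pm(N_eg_{e^*}+g_eM_{e^*})$, with the sign $+$ exactly for $e\in\Lambda_1$. The composite is $\lambda f-f\lambda=0$. The kernel on the left is $\Hom_{\Pi^\lambda}(M,N)$. The trace pairing identifies the cokernel on the right with the dual of $\Hom_{\Pi^\lambda}(N,M)$. The Euler characteristic is $([M],[N])_\Lambda$. Therefore
\[
n_u:=\dim\Hom_{\Pi^\lambda}(Xu,L)+\dim\Hom_{\Pi^\lambda}(L,Xu)\ \ge\ ([Xu],[L])_\Lambda .
\]

Every composite $Xu\to L\to Xu$ of $\Pi^\lambda$-linear maps is zero, since $Xu$ is simple and is not a summand of $L$. So the copies of $Xu$ in the socle of $L$ vanish in its top, and $Xu$ occurs at least $n_u$ times as a composition factor of $L$. Thus $\beta-\sum_u|u|\,n_u\gamma$ has nonnegative coordinates. By \eqref{eq:fold} we have $\sum_u|u|\,n_u\ge(\gamma,\beta)$. Hence $s_\gamma\beta=\beta-(\gamma,\beta)\gamma$ has nonnegative coordinates too.
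\end{proof}

\begin{Def}
Let $\gamma$ be a Schur root, and let $s_{i_1}\cdots s_{i_k}$ be a reduced word of $s_\gamma$, with roots $\zeta_j$. Define
\begin{equation}\label{eq:b}
b_\gamma=b_{i_1}^{\epsilon_1}\cdots b_{i_k}^{\epsilon_k},\qquad
\epsilon_j=\begin{cases}+1&\text{if }\zeta_j=\gamma,\\ \sgn\omega(\gamma,\zeta_j)&\text{otherwise.}\end{cases}
\end{equation}
\end{Def}

The signs are nonzero by Lemma~\ref{lem:stab}(1) and Proposition~\ref{prop:key}. They are the signs of any regular $\theta$ near $\omega(\gamma,-)$ with $\theta(\gamma)>0$. So $b_\gamma$ does not depend on the word, by Lemma~\ref{lem:dyer}. Note that $b_{\alpha_i}=b_i$.

\begin{lem}\label{lem:near}
Let $X$ be weighted exceptional with Schur root $\gamma$, and let $\theta_0\in D(X)$. Then $g_\theta(s_\gamma)=b_\gamma^{\sgn\theta(\gamma)}$ for all regular $\theta$ sufficiently close to $\theta_0$.
\end{lem}
\begin{proof}
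By Proposition~\ref{prop:key}, each root in the finite set $N(s_\gamma)\setminus\{\gamma\}$ has constant nonzero sign on the convex set $D(X)$. This set contains $\omega(\gamma,-)$, which settles the case $\theta(\gamma)>0$. If $\theta(\gamma)<0$, then $\theta\circ s_\gamma$ is close to $\theta_0\circ s_\gamma=\theta_0$ and is positive on $\gamma$. Now use $1=g_\theta(s_\gamma)\,g_{\theta\circ s_\gamma}(s_\gamma)$.
\end{proof}

\subsection{The dual braid relations}

\begin{prop}\label{prop:rel}
Consider the rank two subcategory generated by two consecutive terms of a complete weighted exceptional sequence. In the notation of Example~\ref{ex:two},
\[
b_{z_k}b_{z_{k+1}}=b_\alpha b_\beta\quad\text{in }\Br\Delta,\quad\text{for all }k.
\]
\end{prop}
\begin{proof}
Move the two terms to the front, and let $X_3,\dots,X_n$ be the others. The form $\theta_0=\sum_{j\ge3}\langle X_j,-\rangle$ vanishes on $\alpha$ and $\beta$, so it is fixed by $s_\alpha$ and $s_\beta$. By Lemma~\ref{lem:stab}(2) it lies in $D(A)\cap D(B)$.

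Fix $\gamma=z_l\neq\alpha$ and put $\eta=\langle z_{l+1},-\rangle$. Then $\eta(\gamma)=0$. Also $\eta(\alpha)>0$, since it is the $\alpha$-coordinate of $z_{l+1}\ne\beta$. Apply Lemma~\ref{lem:stab}(2) to $(Z_l,Z_{l+1},X_3,\dots,X_n)$. It gives $\theta_0+\varepsilon\eta\in D(Z_l)$ for all $\varepsilon>0$.

Write $s_\gamma=s_{\beta_0}\cdots s_{\beta_p}$ with $\beta_j\in\{\alpha,\beta\}$, and put $w_j=s_{\beta_0}\cdots s_{\beta_{j-1}}$. Choose $\varepsilon$ small. Then choose a regular $\theta$ very close to $\theta_0+\varepsilon\eta$ with $\theta(\gamma)>0$. All the forms $\theta\circ w_j$ are close to $\theta_0$. Using Lemma~\ref{lem:near} for $Z_l$, then \eqref{eq:cocycle}, and then Lemma~\ref{lem:near} for $A$ and $B$, we get
\[
b_\gamma=g_\theta(s_\gamma)=\prod_{j=0}^p g_{\theta\circ w_j}(s_{\beta_j})=\prod_{j=0}^pb_{\beta_j}^{\sgn\theta(w_j\beta_j)}.
\]
Here $\theta(w_j\beta_j)$ has the sign of $\eta(w_j\beta_j)$ whenever the latter is nonzero.

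Let $\gamma=z_{-k}$ with $1\le k<m$. Use the alternating word of length $2k+1$ starting with $s_\alpha$. Then $w_j\beta_j=q_{j+1}\alpha+q_j\beta$, which is $\gamma$ for $j=k$. The values $\eta(w_j\beta_j)$ satisfy the recursion of the $q_j$, vanish at $j=k$ and are positive at $j=0$. So they are $Cq_{k-j}$ with $C>0$. The exponents are thus $+1$ for $j\le k$ and $-1$ for $j>k$, and
\[
b_{z_{-k}}=p_{k+1}p_k^{-1},\qquad\text{where } p_k=\underbrace{b_\alpha b_\beta b_\alpha\cdots}_k .
\]
This also holds for $k=0$. Hence $b_{z_{-k}}b_{z_{1-k}}=p_{k+1}p_{k-1}^{-1}=b_\alpha b_\beta$ for $1\le k<m$. If $m<\infty$, these pairs and $(\alpha,\beta)$ are all the pairs.

If $m=\infty$, it remains to treat $\gamma=z_{k+1}$ with $k\ge1$. Now $\eta(\beta)<0$. The alternating word of length $2k+1$ starting with $s_\beta$ has exponents $-1$ for $j<k$ and $+1$ for $j\ge k$. So $b_{z_{k+1}}=(p'_k)^{-1}p'_{k+1}$, where $p'_k=\cdots b_\alpha b_\beta$ has $k$ factors. Again this holds for $k=0$, and $b_{z_k}b_{z_{k+1}}=(p'_{k-1})^{-1}p'_{k+1}=b_\alpha b_\beta$.
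\end{proof}

Let $c=s_1\cdots s_n$. Every Coxeter element of $W$ has this form for some acyclic orientation. Let $R(c)$ be the set of $n$-tuples of reflections with product $c$; these are the reduced reflection factorizations of $c$. The \emph{dual Artin group} $\Br^*(c)$ has a generator $\bar r$ for each reflection $r$ occurring in $R(c)$. Its relations say that $\bar r_1\cdots\bar r_n$ is the same for all $(r_1,\dots,r_n)\in R(c)$.

\begin{thm}\label{thm:dual}
The map $b_i\mapsto\bar s_i$ is an isomorphism $\Br\Delta\to\Br^*(c)$. Its inverse sends $\bar s_\gamma$ to $b_\gamma$.
\end{thm}
\begin{proof}
The Hurwitz action on $R(c)$ is transitive \cite[Thm.~1.4]{IS}. We first recall why the map is a well-defined surjection. By cancellation, a Hurwitz move on a tuple in $R(c)$ induces the Hurwitz move on the corresponding generators. So the $\bar s_i$ generate $\Br^*(c)$. Making $s_i,s_j$ adjacent and applying $m_{ij}$ moves to them gives the braid relation for $\bar s_i,\bar s_j$.

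By transitivity, each tuple in $R(c)$ has the form $(s_{\gamma_1},\dots,s_{\gamma_n})$ for the Schur roots of a sequence obtained from $(S_1,\dots,S_n)$ by braid moves. By Proposition~\ref{prop:rel} these moves preserve the product $b_{\gamma_1}\cdots b_{\gamma_n}$, which therefore equals $b_1\cdots b_n$. So $\bar s_\gamma\mapsto b_\gamma$ defines a homomorphism. It is left inverse to the surjection above.
\end{proof}

%=========================================================
\section{Cluster braid groups: acyclic case}\label{sec:cluster}
%=========================================================
\subsection{Cluster exchange graphs}
Let $\h\simeq\rep\Lambda$ be a weighted category of rank $n$. We represent CTOs of the cluster category of $\Lambda$ by two-term silting objects of $D^b(\h)$. These are the basic objects $M\oplus P[1]$ with $|\Lambda_0|$ summands, where $P$ is projective and $\Ext^1(M,M)=\Hom(P,M)=0$. We put $\dv P[1]=-\dv P$.

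\begin{Def}
A \emph{weighted CTO} is a CTO of the form $\Y=\bigoplus_{i=1}^n\bigoplus_uY_iu$ with all $Y_iu$ indecomposable. The $n$ families $\{Y_iu\}_u$, denoted simply by $Y_i$, are its \emph{weighted summands}. The \emph{cluster complex} $\Cpx(\h)$ is the simplicial complex whose facets are the sets of weighted summands of weighted CTOs. The \emph{initial} weighted CTO is $\Y_\Delta=\bigoplus_{i,u}P_iu$.
\end{Def}

\begin{lem}\label{lem:order}
After removing shifts, the weighted summands of a weighted CTO can be ordered into a complete weighted exceptional sequence.
\end{lem}
\begin{proof}
Let $Y$ be a weighted summand with its shift removed. Suppose that there is a nonzero map $Yu\to Y$ with $u\ne\mathbf 1$. Neither it nor its adjoint $Y\to Yu^*$ is invertible. Since $|Yu|=|Yu^*|\ge|Y|$, (E1) shows that the first is surjective and the second injective. Their composite is nonzero and neither injective nor surjective, contradicting (E1). So $Y$ is weighted exceptional.

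If $\hom(Y_i,Y_j)\neq0$, then every $Y_iu$ has a nonzero map to some $Y_jv$. By (E1), this relation has no cycles among distinct weighted summands of $M$, or of $P$. Order both groups accordingly, and put those of $P$ last.
\end{proof}

For a simplex $\sigma$, let $U$ be the sum of the objects in it, and let
\[
\h_\sigma=\{M\in\h\mid\Hom^\bullet(U,M)=0\}.
\]
Move the terms of $\sigma$ to the end of a complete sequence. By (E2) and Proposition~\ref{prop:ringel}, $\h_\sigma$ is a weighted category of rank $n-|\sigma|$, and its positive roots lie in $\Phi^+$. Let $\pi_\sigma$ be the left adjoint of the inclusion $D^b(\h_\sigma)\to D^b(\h)$. It commutes with the action of $\F$, and it preserves $\dv$ modulo the span of $\sigma$.

\begin{lem}\label{lem:link}
The functor $\pi_\sigma$ identifies the link of $\sigma$ with $\Cpx(\h_\sigma)$.
\end{lem}
\begin{proof}
By induction we may assume that $\sigma$ is a single vertex $X$. We use silting reduction \cite[\S3]{IY}, \cite[Thm.~4.12]{Ja}. Let $\mathcal Z$ consist of the objects $Y$ with $\Hom(U,Y[p])=\Hom(Y,U[p])=0$ for $p>0$. Then $\pi_\sigma$ induces an equivalence $\mathcal Z/[U]\to D^b(\h_\sigma)$, and a bijection from the CTOs containing $U$ to the CTOs of $\h_\sigma$. It clearly sends weighted CTOs to weighted CTOs.

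Conversely, let $\bar Y$ be a weighted summand of a weighted CTO of $\h_\sigma$. Up to shifts, $(\bar Y,X)$ is a weighted exceptional pair. By Lemma~\ref{lem:dich}, $\Hom(\bar Y,U[p])\neq0$ for at most one $p$. If there is no such $p\geq1$, put $Y=\bar Y$. Otherwise define $Y$ by the triangle $Y\to\bar Y\to U'[p]$ of the inverse braid move, where $U'\in\operatorname{add}U$. Then $\Hom^\bullet(Y,U)=0$, and $\Hom^\bullet(U,Y)$ is concentrated in degree $1-p$. In both cases the $Yu$ are indecomposable objects of $\mathcal Z$ lifting the $\bar Yu$. So the lifted CTO is weighted.
\end{proof}

If $|\sigma|=n-1$, then $\h_\sigma$ is semisimple, with simple objects $Su$. Its cluster complex consists of the two points $S$ and $S[1]$. Thus $\sigma$ lies in exactly two weighted CTOs. They differ by the commuting mutations at the objects of one weighted summand, which is the \emph{weighted mutation} of \cite{HHQ}.

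The \emph{exchange graph} $\uCEG(\Delta)$ has the weighted CTOs as vertices and these $\sigma$ as edges. The \emph{label} of the edge $\sigma$ is the Schur root $\dv S$. The oriented graph $\CEG(\Delta)$ has two opposite \emph{forward mutations} for each edge. We call the one from $S$ to $S[1]$ \emph{green}, and the other \emph{red}.

\begin{Ex}\label{ex:polygon}
Let $|\sigma|=n-2$, and use the notation of Example~\ref{ex:two} for $\h_\sigma$. Its projectives are $B$ and the cover $P_A$ of $A$. By Lemmas~\ref{lem:order} and~\ref{lem:dich}, the weighted CTOs of $\h_\sigma$ are the consecutive pairs $\{N_{k-1},N_k\}$ in the following table. The last row gives the label $\lambda_k$ of the edge that keeps $N_k$.
\[
\begin{array}{c|ccccccccc}
k&\cdots&-1&0&1&2&3&4&5&\cdots\\\hline
N_k&\cdots&Z_{-1}&A&B[1]&P_A[1]&B&Z_2&Z_3&\cdots\\
\lambda_k&\cdots&z_{-2}&z_{-1}&\alpha&\beta&\alpha&\beta&z_2&\cdots
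\end{array}
\]
If $m=\infty$ they form a line. Otherwise they form an \emph{$(m+2)$-gon}, and we read $k$ modulo $m+2$.

Let $x_k$ be the forward mutation $\{N_{k-1},N_k\}\to\{N_k,N_{k+1}\}$, and let $y_k$ be the opposite one. For $k\ne2,3$ the object $N_{k-1}$ lies in the perpendicular category of $N_k$, so $x_k$ is green. For $k=2,3$ it projects to $B[1]$ and $A[1]$ respectively, so $x_k$ is red.

The \emph{weighted quiver} $\mathbf Q_\Y$ of a weighted CTO has its weighted summands as vertices. Two of them, reducing to $N_{k-1}$ and $N_k$ when the others are kept, are joined by an arrow $N_{k-1}\to N_k$ of weight $m$. There is no arrow if $m=2$. Thus $x$ is mutation at the tail of the arrow and $y$ is mutation at its head.
\end{Ex}

\begin{thm}\label{thm:cpx}
The complex $\Cpx(\h)$ is homotopy equivalent to $S^{n-1}$ if $W$ is finite, and is contractible otherwise.
\end{thm}
\begin{proof}
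Let $\T$ be the set of $d\in V^*$ that are positive on all but finitely many positive roots. This is the interior of the Tits cone \cite{Vi}. It is open, convex and $W$-invariant, and the root hyperplanes are locally finite in it. If $W$ is finite then $\T=V^*$, and otherwise $0\notin\T$. So it suffices to prove that $\Cpx(\h)\simeq\T^\times:=\T\setminus\{0\}$.

For $d\in\T^\times$, let $K(d)$ be the full subcomplex on the vertices $Y$ with $d(Y)<0$. For a nonempty simplex $\sigma$, let $O_\sigma=\{d\in\T\mid d(Y)<0\text{ for all }Y\in\sigma\}$.

\smallskip
\emph{Step 1: each $K(d)$ is contractible.} We use induction on $n$. For $n=1$ it is a point, so let $n\ge2$.

If $d'$ is close to $d$, then $K(d)\subset K(d')$, and $d$ vanishes on all the new vertices. Let $\sigma$ be a simplex consisting of new vertices. The space $V$ is the direct sum of the span of $\sigma$ and the root space of $\h_\sigma$. So $d$ restricts to a nonzero element $\bar d$ of the cone $\T$ of $\h_\sigma$.

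By Lemma~\ref{lem:link}, the part of the link of $\sigma$ lying in $K(d)$ is $K(\bar d)$, which is contractible by induction. We obtain $K(d')$ from $K(d)$ by attaching the joins $\sigma*K(\bar d)$ along $\partial\sigma*K(\bar d)$, in order of increasing dimension of $\sigma$. Both joins are contractible, so $K(d)\simeq K(d')$.

Thus the homotopy type of $K(d)$ is locally constant on the connected space $\T^\times$. If $d$ is positive on all simple roots, then $K(d)$ is the simplex on the $P_i[1]$.

\smallskip
\emph{Step 2: each $O_\sigma$ is contractible.} It is convex, so we need only find a point in it. Let $\beta_1,\dots,\beta_r$ be the roots of the unshifted vertices of $\sigma$. They satisfy $(\beta_i,\beta_j)\ge0$, because $\ext$ vanishes between these vertices.

Start with a form $d_0$ that is positive on all simple roots. Whenever the current form $d$ has $d(\beta_i)>0$, replace it by $d\circ s_{\beta_i}$. This makes the value on $\beta_i$ negative and increases none of the other values $d(\beta_j)$. After at most $r$ steps we reach $d=d_0\circ w$, negative on all the $\beta_i$, where $w$ is a product of the $s_{\beta_i}$.

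If $P_l[1]\in\sigma$, then no $\beta_i$ involves $\alpha_l$. So the root $w(\dv P_l)$ has $\alpha_l$-coordinate $1$ and is positive. Hence $d(P_l[1])<0$, and $d\in O_\sigma$.

\smallskip
\emph{Step 3.} The root hyperplanes cut $\T^\times$ into relatively open convex cells. Order them by reverse inclusion of closures. Open stars of cells are convex, so an open union of cells is weakly equivalent to its poset of cells \cite[Thm.~6]{Mc}.

Consider the set of pairs $(\sigma,e)$, where $\sigma$ is a nonempty simplex and $e\subset O_\sigma$ is a cell. It is downward closed in the product of the two posets. Its fibre over $e$ is the face poset of $K(d)$ for any $d\in e$. Its fibre over $\sigma$ is the poset of cells of $O_\sigma$. All these fibres are contractible by Steps 1 and 2. By Quillen's lemma \cite[Cor.~1.8]{Qu}, the two posets are homotopy equivalent.
\end{proof}

\begin{cor}\label{cor:pi1}
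The 2-complex $E(\h)$ obtained from $\uCEG(\Delta)$ by filling in all $(m+2)$-gons is connected and simply connected.
\end{cor}
\begin{proof}
For $n\le2$ it is an edge, a disc or a line. For $n\geq3$, cover it by the subcomplexes $E_Y$ of those cells whose simplex contains a given vertex $Y$. The nerve of this cover is $\Cpx(\h)$, which is simply connected by Theorem~\ref{thm:cpx}. By Lemma~\ref{lem:link}, the nonempty intersections are points or complexes $E(\h_\sigma)$. These are simply connected by induction. The nerve theorem \cite[Thm.~6]{Bj} completes the proof.
\end{proof}

In particular, every weighted CTO is reachable from $\Y_\Delta$ by weighted mutations.

\subsection{Cluster braid groups for weighted quivers}
We compose paths from left to right.

\begin{Def}\label{def:ceg}
The \emph{cluster exchange groupoid} $\ceg(\Delta)$ is the quotient of the path groupoid of $\CEG(\Delta)$ by the following relations. They are imposed at every vertex of every line or polygon of Example~\ref{ex:polygon}:
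\[
x^2y=yx^2\qquad\text{and, if }m<\infty,\qquad x^2=y^m .
\]
The \emph{local twist} $t_i$ at $\Y$ is the 2-cycle of forward mutations at the $i$-th weighted summand. The \emph{cluster braid group} $\CT_\Delta(\Y)$ is the subgroup of $\pi_1(\ceg(\Delta),\Y)$ generated by $t_1,\dots,t_n$.
\end{Def}

\begin{remark}
For an ordinary quiver, $\mathbf Q_\Y$ records the irreducible maps between the summands of $\Y$, and we recover the groupoid of \cite{KQ}. For finite $\Delta$, our graph is the fusion-stable exchange graph, which is the one used in \cite{HHQ} by \cite[Thm.~5.2]{QZ}. There the hexagon relation $x^2y=yx^2$ follows from $x^2=y^m$, so we recover \cite[Def.~4.9]{HHQ}.

The opposite convention for the arrows of $\mathbf Q_\Y$ exchanges $x$ and $y$, and gives the opposite groupoid. This is harmless, because reversing words is an anti-automorphism of $\Br\Delta$.
\end{remark}

The next proof follows \cite[\S2.4]{KQ}.

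\begin{prop}\label{prop:conj}
Let $z\colon\Y\to\Y'$ be the forward mutation at $i$, and let $t_j$ and $t_j'$ be the local twists at $\Y$ and $\Y'$. Then
\[
z^{-1}t_jz=\begin{cases}(t'_i)^{-1}t'_jt'_i&\text{if there is an arrow }j\to i\text{ in }\mathbf Q_\Y,\\ t'_j&\text{otherwise.}\end{cases}
\]
Moreover, $\CT_\Delta(\Y)=\pi_1(\ceg(\Delta),\Y)$.
\end{prop}
\begin{proof}
Let $z'$ be the forward mutation opposite to $z$, so that $t_i=zz'$ and $t_i'=z'z$. The case $j=i$ is clear. For $j\ne i$, work in the line or polygon of the pair $i,j$.

If $z$ is of type $x$, the hexagon relation reads $zt_j'=t_jz$. When $m=2$, the relation $x^2=y^2$ gives the same conclusion for type $y$. In the remaining case there is an arrow $j\to i$ and $z'$ is of type $x$. Then $t_j=(z')^{-1}t_j'z'$, which gives the formula.

So the groups $\CT_\Delta(\Y)$ form a normal subgroupoid. In the quotient, opposite forward mutations are mutually inverse, the hexagon relations are trivial, and $x^2=y^m$ fills in a polygon. The quotient therefore has the fundamental group of $E(\h)$, which is trivial by Corollary~\ref{cor:pi1}.
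\end{proof}

\subsection{Cluster braid groups as braid groups}
Define a functor $\Theta$ from the path groupoid of $\CEG(\Delta)$ to $\Br\Delta$ by
\[
\Theta(z)=\begin{cases}b_\gamma&\text{if $z$ is green with label }\gamma,\\ 1&\text{if $z$ is red.}\end{cases}
\]

\begin{lem}\label{lem:functor}
The functor $\Theta$ factors through $\ceg(\Delta)$.
\end{lem}
\begin{proof}
Use the notation of Example~\ref{ex:polygon}, and write $h_k=b_{\lambda_k}$. Then $\Theta(x_ky_k)=\Theta(y_kx_k)=h_k$. By the table and Proposition~\ref{prop:rel},
\begin{equation}\label{eq:h}
h_kh_{k+1}=b_\alpha b_\beta\quad(k\ne2),\qquad h_1=h_3=b_\alpha,\qquad h_2=h_4=b_\beta .
\end{equation}

The hexagon relation is $x_kx_{k+1}y_{k+1}=y_{k-1}x_{k-1}x_k$. For $k=2,3$ its image is $h_{k+1}=h_{k-1}$. For other $k$ its image is $h_kh_{k+1}=h_{k-1}h_k$. Both follow from \eqref{eq:h}.

The polygon relation is $x_kx_{k+1}=y_{k-1}y_{k-2}\cdots y_{k-m}$. Its right side contains each $y_l$ with $l\ne k,k+1$ once. We have $\Theta(y_3)=b_\alpha$ and $\Theta(y_2)=b_\beta$, while $\Theta(y_l)=1$ for all other $l$. For $k=1,2,3$, both sides map to $b_\alpha$, $1$, $b_\beta$ respectively. For other $k$, the left side maps to $h_kh_{k+1}$ and the right side to $\Theta(y_3y_2)=b_\alpha b_\beta$. These agree by \eqref{eq:h}.
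\end{proof}

\begin{thm}\label{thm:main}
Let $\oD$ be an acyclic weighted quiver, and let $\Y$ be a weighted CTO whose edges have labels $\gamma_1,\dots,\gamma_n$. Then
\[
\Theta\colon\pi_1(\ceg(\Delta),\Y)=\CT_\Delta(\Y)\longrightarrow\Br\Delta,\qquad t_i\longmapsto b_{\gamma_i},
\]
is an isomorphism. For $\Y=\Y_\Delta$ it sends $t_i$ to $b_i$.
\end{thm}
\begin{proof}
The equality is Proposition~\ref{prop:conj}. The groupoid is connected, so it suffices to treat $\Y_\Delta$.

Keeping all the $P_l$ with $l\neq i$ gives the category generated by the $S_iu$. So $\gamma_i=\alpha_i$ and $\Theta(t_i)=b_i$. Keeping all the $P_l$ with $l\ne i,j$ gives a rank two category of weight $m=m_{ij}$, in which $\{t_i,t_j\}=\{xy,yx\}$.

Suppose that $m<\infty$. The word $x^2=y^m$ commutes with both $x$ and $y$. Collecting its powers shows that both alternating products of $m$ factors $xy$ and $yx$ equal $x^{m+2}$, as in \cite[Lem.~4.11]{HHQ}. Hence $b_i\mapsto t_i$ defines a surjection $\Psi\colon\Br\Delta\to\CT_\Delta(\Y_\Delta)$. Since $\Theta\Psi$ is the identity, $\Psi$ and $\Theta$ are mutually inverse.
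\end{proof}

\begin{remark}
Choose a mutation sequence from $\Y_\Delta$ to $\Y$, and transport the braid relations along it by Proposition~\ref{prop:conj}. This presents $\CT_\Delta(\Y)$ on its $n$ local twists, with one relation for each finite $m_{ij}$. For finite $\Delta$, the group so presented is $\Br(\mathbf Q_\Y,\mathbf W_\Y)$ by \cite[Thm.~3.5]{HHQ}, and we recover \cite[Thm.~1.1]{HHQ}.
\end{remark}

\begin{Ex}
Let $n=3$ and $a_{12}=a_{13}=a_{23}=2$. The Schur root $\gamma=s_1s_3\alpha_2=6\alpha_1+\alpha_2+2\alpha_3$ has reflection $s_1s_3s_2s_3s_1$. The first two roots of this word are $\alpha_1$ and $2\alpha_1+\alpha_3$, on which $\omega(\gamma,-)$ takes the values $6$ and $-2$. The last two give the values $2$ and $-6$. So every local twist with label $\gamma$ maps to $b_1b_3^{-1}b_2b_3b_1^{-1}$.
\end{Ex}

\subsection{Spherical twist groups}
Let $Q$ be an ordinary acyclic quiver with weighted graph $\Delta$, and let $\Gamma$ be its Ginzburg dg algebra with zero potential. The simple objects $S_i$ of the canonical heart $\h_\Gamma$ of $\pvd\Gamma$ are 3-spherical. Their twists $\varphi_i$ satisfy the braid relations, and generate the spherical twist group $\operatorname{ST}(\Gamma)$.

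By \cite[\S2.5]{KQ}, the exchange groupoid $\mathcal{EG}^\circ(\Gamma)$ of reachable hearts covers $\ceg(\Delta)$, and the local twist $t_i$ has monodromy $\varphi_i^{-1}$. King and Qiu expect this cover to be universal. By Theorem~\ref{thm:main}, it is universal if and only if no nontrivial element of $\Br\Delta$ fixes $\h_\Gamma$.

Suppose that $Q$ has at most two arrows between any two vertices. Form $\widehat Q$ by adding two vertices $f,o$, an arrow $f\to o$, and one arrow from each vertex of $Q$ to each of $f$ and $o$. Let $Z$ be the zigzag algebra of $\widehat Q$, graded by path length. The twists at the projectives $Ze_i$, $i\in Q_0$, define an action $g\mapsto B_g$ of $\Br\Delta$ on bounded complexes of graded projective $Z$-modules up to homotopy. We quote the following from the preprint \cite[\S1.2]{OAI}, where it is the case $X=\emptyset$ of the assertion $H(S,1)=A_X$.
\begin{equation}\label{eq:oai}
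B_g(Ze_f)\simeq Ze_f\quad\text{only if}\quad g=1.
\end{equation}

\begin{cor}\label{cor:st}
Let $Q$ be acyclic with at most double arrows. Granting \eqref{eq:oai}, we have $\CT_\Delta(\Y_\Delta)\cong\Br\Delta\cong\operatorname{ST}(\Gamma)$, and $\mathcal{EG}^\circ(\Gamma)$ is simply connected.
\end{cor}
\begin{proof}
Suppose that $g\in\Br\Delta$ fixes $\h_\Gamma$, so that it permutes the $S_i$, $i\in Q_0$. We must show that $g=1$. Regard $\pvd\Gamma$ as the thick subcategory generated by these objects in $\pvd\widehat\Gamma$, where $\widehat\Gamma$ is the Ginzburg dg algebra of $\widehat Q$. Put $M=g(S_f)$.

The twists $\varphi_i$ do not change cohomology at the vertices $f$ and $o$. So the composition factors of $H^\bullet(M)$ are one copy of $S_f$, in degree zero, and some $S_i$ with $i\in Q_0$. For $i\in Q_0$ and $p\le0$ we have
\[
\Hom(S_i,M[p])=\Hom(M,S_i[p])=0,
\]
since this holds for $S_f$ and $g$ permutes the $S_i$. Thus the lowest cohomology of $M$ is in degree zero, with socle $S_f$. Likewise its highest cohomology is in degree zero, with top $S_f$. Hence $M\cong S_f$.

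The algebra $Z$ is bigraded, with the arrows of $\widehat Q$ in degree $(1,0)$ and their duals in degree $(0,1)$. Giving them degrees $1$ and $2$ makes $Z$ the Koszul dual of $\widehat\Gamma$, with zero differential. So $\per Z\simeq\pvd\widehat\Gamma$, with projectives corresponding to simples, cf.\ \cite[Appendix]{Ke}.

The minimal complex $C$ of $B_g(Ze_f)$ is bigraded, and its totalization corresponds to $M$. As the differential of $C$ is radical, its number of indecomposable terms is the total dimension of the cohomology of $(Z/\operatorname{rad}Z)\otimes_Z^{\mathbf L}\operatorname{Tot}C$. This is $1$, because $M\cong S_f$. The twists at vertices of $Q$ never remove the original term $Ze_f$. So $C=Ze_f$, and $g=1$ by \eqref{eq:oai}.
\end{proof}

\begin{remark}
Han, He and Qiu expect their theorem to hold for all quivers with potential of finite mutation type \cite[Rem.~4.14]{HHQ}. Theorem~\ref{thm:main} determines the cluster braid group for the affine types, including $\widetilde E_6,\widetilde E_7,\widetilde E_8$. It does not cover the classes without an acyclic quiver, such as the elliptic types and $X_6,X_7$. In infinite type we also do not claim a presentation read off from the cycles of $\mathbf Q_\Y$ alone.
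\end{remark}

\end{document}
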